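# The KH-isomorphism conjecture for cube complexes, Garside lattices and linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bartels and Lück proved that the isomorphism conjecture for homotopy $K$-theory passes from the stabilizers of an action on a tree to the acting group. We prove the same for arbitrary actions on finite-dimensional CAT(0) cube complexes and on Garside lattices of finite height. The latter include the extended Bruhat–Tits buildings of $GL_n$ over all discretely valued fields. No properness, cocompactness or local finiteness is assumed. It follows that the conjecture holds, with coefficients, for every linear group over every commutative ring and for every Euclidean Artin group.

## 1. Introduction

The $KH$-isomorphism conjecture for a group $G$ and a ring $R$ says that the assembly map
$$H_*^G(E_{\mathcal{FIN}}G;\mathbf{KH}_R)\longrightarrow KH_*(RG)$$
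is bijective. Here $KH$ is Weibel's homotopy $K$-theory [W2]. The conjecture *with coefficients* allows any $\mathbb Z$-linear stable category with $G$-action in place of $R$ (see Section 2).

### Previous results

The main theorem of Bartels and Lück [BL, Theorem 0.5] says that the conjecture and its fibered form are inherited under directed unions and actions on trees. More general colimits are treated in [BEL].

The other main source of examples is the $K$-theoretic Farrell–Jones conjecture with coefficients, which implies the $KH$-conjecture. By work of Bartels, Bestvina, Farrell, Kammeyer, Lück, Reich, Rüping, Wegner and others, it holds for hyperbolic groups, CAT(0) groups, virtually solvable groups, lattices and mapping class groups; see [L] and [BKW, Theorem 1.7]. The results closest to ours are these.

* **Linear groups.** The Farrell–Jones conjecture holds for subgroups of $GL_n(\mathbb Q)$ and $GL_n(\mathbb F_q(t))$ [Rü]. The buildings used there are locally finite.
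* **Cube complexes.** Proper cocompact actions are covered by the theorem for CAT(0) groups, and acylindrical actions on trees by [Kn]. For proper actions without cocompactness, the analytic Baum–Connes conjecture is known [HK]; see also [BGHN].
* **Garside and Artin groups.** The Farrell–Jones conjecture holds for Garside groups with finitely many simple elements [HO] and for certain families of Euclidean Artin groups [Ro].

### New results

**Definition.** A *Garside semilattice of height at most $n$* is a nonempty poset $P$ with binary joins and an order automorphism $\varphi$ such that:

1. $x<\varphi x$ for all $x$;
2. for all $x,y$ there is an $r$ with $x\le\varphi^r y$;
3. every chain $x=x_0<\dots<x_k=\varphi x$ has $k\le n$.

Group actions on $P$ must preserve the order and commute with $\varphi$.

This includes the Garside lattices of [HH] of bounded height. Intervals may be infinite. One example is the poset of lattices in an $n$-dimensional vector space over a discretely valued field, with $\varphi$ the inverse of a uniformizer. Finite nonempty products of examples are again examples.

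**Theorem A.** *Let $G$ act by automorphisms on a finite-dimensional CAT(0) cube complex $X$, or on a Garside semilattice $P$ of finite height. In the second case let $X$ be the order complex of $P$. Then for every ring $R$ the map*
$$H_*^G(X;\mathbf{KH}_R)\longrightarrow KH_*(RG)$$
*is bijective. The same holds with coefficients, and with $KH$ replaced by any $\mathbb A^1$-invariant localizing invariant that preserves filtered colimits.*

For cube complexes of dimension one, the first assertion is the tree property of [BL, Theorem 11.1].

**Corollary B.** *In this situation, suppose all isotropy groups of $X$ satisfy the $KH$-conjecture for $R$. Then so does $G$. The same holds for the fibered conjecture for $R$ and for the conjecture with coefficients.*

**Corollary C.** *The $KH$-conjecture with coefficients holds for:*

1. *every subgroup of $GL_m(A)$, for every commutative ring $A$ and every $m$;*
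2. *every group acting with finite stabilizers on a finite-dimensional CAT(0) cube complex or on a Garside semilattice of finite height;*
3. *every Artin group of Euclidean type.*

**Corollary D.** *Let $G$ be as in Corollary C, and let $R$ be a ring with $N\cdot R=0$ for some $N\ge1$. Then the algebraic $K$-theory assembly map*
$$H_*^G(E_{\mathcal{FIN}}G;\mathbf K_R)[1/N]\longrightarrow K_*(RG)[1/N]$$
*is bijective.*

To my knowledge Theorem A is new in both cases, and the $KH$-conjecture was not known even for $SL_3(\mathbb Z[x])$, $SL_3(\mathbb F_p[x,y])$ or $GL_3(\mathbb C)$. We make no claim about the integral $K$-theoretic conjecture or about infinite-dimensional cube complexes.

### Method and credits

We transfer to constructible sheaves on a compact acyclic complex of projectivized seminorms. Its strata have infinite cyclic covers, and homotopy invariance lets us pass to these covers. Each seminorm then either lengthens a chain of ideals in $P$, or lies in a locus whose contribution vanishes. The height of $P$ bounds the number of steps.

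Transfer to a compactification goes back to Farrell and Jones, and our categorical formulation follows Meyer and Nest [MN]. The use of seminorms and of their pointwise maxima comes from [GI] and from tropical convexity [JSY]. Lemma 2.3 is an equivariant form of the Pimsner–Voiculescu and Waldhausen sequences; compare [T]. The choice of valuations for a linear group follows [AS] and [GHW].

## 2. Null categories

A *$G$-category* is a small, idempotent complete, $\mathbb Z$-linear stable $\infty$-category with $G$-action. Tensor products are over $\mathbb Z$. We write $\mathbf 1=\operatorname{Perf}(\mathbb Z)$, with trivial action, and $C[t]=C\otimes\operatorname{Perf}(\mathbb Z[t])$. Exact sequences are Verdier sequences up to idempotent completion.

The crossed product $C_{hG}=\operatorname{colim}_{BG}C$ is generated by the objects of $C$, with mapping complexes $\bigoplus_g\operatorname{Hom}_C(x,gy)$. Crossed products and tensor products with a fixed category preserve colimits and fully faithful functors. Hence they preserve exact sequences.

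Let $E$ be a spectrum-valued functor on such categories without action. Suppose it sends exact sequences to fibre sequences, preserves filtered colimits and inverts $C\to C[t]$. An example is
$$KH(C)=|K(C\otimes\operatorname{Perf}\mathbb Z[\Delta^\bullet])|.$$
For a $G$-category $A$, the functor $G/H\mapsto E(A_{hH})$ defines a $G$-homology theory $H^G(-;E_A)$. This is what we mean by coefficients. For $E=KH$ and $A=\operatorname{Perf}(R)$ it is the theory of [BL]; see [BKW, §1] for the comparison of the underlying $K$-theory spectra.

Fix a family $\mathcal F$ of subgroups of $G$. Call a functor $\Phi$ from $G$-categories to spectra *admissible* if:

* it sends exact sequences to fibre sequences and preserves filtered colimits;
* it inverts $C\to C[t]$;
* it vanishes on induced categories $\operatorname{Ind}_H^GC_0=\bigoplus_{G/H}C_0$ for $H\in\mathcal F$.

Call $C$ *null* if $\Phi(C)=0$ for all admissible $\Phi$. If $\Phi$ is admissible, so are $\Phi(-\otimes A)$ and $\Phi((-)^{op})$. Thus null categories are closed under tensoring with any $G$-category and under taking opposites. They are also closed under retracts, extensions and filtered colimits.

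**Lemma 2.1.** *If $\mathbf 1$ is null, then $H^G(E_{\mathcal F}G;E_A)\to E(A_{hG})$ is an equivalence for all $E$ and $A$.*

*Proof.* Let $\Phi(A)$ be the cofibre. The first two axioms hold for each functor $A\mapsto E(A_{hH})$, and hence for $\Phi$. If $A=\operatorname{Ind}_H^GC_0$, then $H^G(X;E_A)\simeq H^H(X;E_{C_0})$, as one checks on $G$-sets. For $H\in\mathcal F$ the space $E_{\mathcal F}G$ is $H$-contractible. So $\Phi$ is admissible. Finally, $A=\mathbf 1\otimes A$ is null. ∎

**Lemma 2.2.** *Suppose an equivariant functor $C\to C[t]$ is the identity at $t=1$ and factors through a null category at $t=0$. Then $C$ is null.*

*Proof.* Both evaluations induce the inverse of the equivalence $\Phi(C)\to\Phi(C[t])$. So the identity of $\Phi(C)$ is zero. ∎

For a poset $P$, let $\langle P\rangle$ be the category of perfect complexes over the linear category with objects $P$, where $\operatorname{Hom}(x,y)$ is $\mathbb Z$ if $x\le y$ and $0$ otherwise.

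**Lemma 2.3.** *If a $(G\times\mathbb Z)$-category $C$ is null as a $G$-category, then $C_{h\mathbb Z}$ is null.*

*Proof.* Let $\Phi$ be admissible. The functor $B\mapsto\Phi((C\otimes B)_{h\mathbb Z})$ is admissible for the group $\mathbb Z$ and the trivial family, because it sends $\operatorname{Ind}_1^{\mathbb Z}B_0$ to $\Phi(C\otimes B_0)=0$. So it suffices to show that $\mathbf 1$ is null for $\mathbb Z$ and the trivial family.

Let $\mathbb Z$ act on the poset $\mathbb Z$ by translation. Inverting all arrows gives an exact sequence $\mathcal N\to\langle\mathbb Z\rangle\to\mathbf 1$, where $\mathcal N$ is generated by the complexes $c_i=\operatorname{Cone}(i\to i+1)$.

The cohomology of the mapping complexes between the $c_i$ has a basis consisting of the identities and the maps $c_{i+1}\to c_i[1]$ given by the identity of $i+1$. Consecutive maps of the second kind compose strictly to zero. These maps and the identities therefore span an equivariant dg model of $\mathcal N$.

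In this model and in $\langle\mathbb Z\rangle$, multiply each generating arrow by $t$. At $t=0$ both functors factor through $\bigoplus_{\mathbb Z}\mathbf 1$, which is induced. By Lemma 2.2 both categories are null, and hence so is $\mathbf 1$. ∎

## 3. Sheaves on profinite complexes

A *locally profinite* space is a locally compact, totally disconnected Hausdorff space.

Let $V$ be a locally profinite $G$-space with a closed, invariant, symmetric and reflexive relation, called adjacency. A *clique* is a nonempty set of pairwise adjacent points. Assume cliques have bounded size. For $K\subset V$ let $\operatorname{Cl}(K)$ be the set of cliques in $K$. Give it the topology generated by the sets $\{\sigma:\sigma\cap O\ne\emptyset\}$ with $O\subset V$ open.

A *complex* is a space
$$Y=\bigcup_{K\in\mathcal K}\operatorname{Cl}(K)\subset\operatorname{Cl}(V),$$
where $\mathcal K$ is an invariant family of compact open subsets of $V$. Let $D(Y)$ be the thick subcategory of the derived $\infty$-category of abelian sheaves on $Y$ generated by the sheaves $\mathbb Z_{\operatorname{Cl}(K')}$, for $K'$ clopen in a member of $\mathcal K$. For closed $Z\subset Y$, let $D(Z)$ be generated by their restrictions. All direct images below are derived. Functors induced by $G$-maps are equivariant.

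A locally profinite space $W$ is itself a complex, with equality as adjacency and all compact open sets in $\mathcal K$. The category $D(W)$ is generated by the $\mathbb Z_U$ with $U$ compact open, and
$$\operatorname{RHom}(\mathbb Z_U,\mathbb Z_{U'})=C(U\cap U',\mathbb Z)$$
lies in degree zero. In particular $D(W)^{op}\simeq D(W)$ equivariantly.

We use four facts.

**(a)** Write a compact open set as $K=\varprojlim K_i$, with finite quotients $K_i$. The images of the cliques of $K$ form a finite simplicial complex on $K_i$. Topologize its set of simplices so that the subcomplexes are closed. Then $\operatorname{Cl}(K)$ is the inverse limit of these finite spaces, because adjacency is closed and cliques have bounded size. So $\operatorname{Cl}(K)$ is a spectral space. Its closed constructible sets are the finite unions of sets $\operatorname{Cl}(K')$ with $K'$ clopen.

**(b)** Sheaf cohomology turns cofiltered limits of spectral spaces along spectral maps into colimits [St]. The integral cohomology of a finite $T_0$-space is that of its order complex.

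**(c)** By Mayer–Vietoris, the constant sheaf on a finite union of closed sets lies in the thick subcategory generated by the constant sheaves on these sets and their intersections.

**(d)** The subspace $Y^{(p)}$ of cliques with $p+1$ elements is locally profinite. Indeed, $\operatorname{Cl}(V)^{(p)}$ is locally a closed subset of a product of $p+1$ disjoint compact open sets, and each $\operatorname{Cl}(K)^{(p)}$ is open in it. The skeleton $Y^{\le p}$ is closed in $Y$.

**Lemma 3.1.** *Let $Z'\subset Z\subset Y$ be closed, with $O=Z\setminus Z'$ contained in some $Y^{(p)}$. Then extension by zero and restriction give an exact sequence*
$$D(O)\to D(Z)\to D(Z').$$

*Proof.* Pass to the filtered union over finite subfamilies of $\mathcal K$. This reduces us to the case that $Z$ is spectral. By (a) and (c), $D(Z)$ is then generated by the $\mathbb Z_U$ with $U$ quasi-compact open.

If $O$ is quasi-compact, the sequence comes from the usual open–closed semiorthogonal decomposition. In general write $O$ as the directed union of its compact open subsets $O_\alpha$. The functor $\operatorname{colim}_\alpha D(Z\setminus O_\alpha)\to D(Z')$ hits the generators. It is fully faithful by (b), since $\operatorname{RHom}(\mathbb Z_U,-)=R\Gamma(U,-)$. Now take the colimit of the exact sequences for the $O_\alpha$. ∎

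Call a locally profinite $G$-space $\Omega$ *negligible* if $D(W)$ is null for every locally profinite $G$-space $W$ admitting a continuous $G$-map to $\Omega$. Any such $W$ is then negligible too.

**Lemma 3.2.**

1. *A locally profinite $G$-space covered by invariant open negligible subsets is negligible.*
2. *Let $\widetilde\Omega\to\Omega$ be a principal $\mathbb Z$-covering with commuting $G$-action. If $\widetilde\Omega$ is negligible, so is $\Omega$.*
3. *Let $Y'$ be a closed invariant subset of a complex $Y$. If each $Y^{(p)}\setminus Y'$ is negligible, then $\Phi(D(Y))\to\Phi(D(Y'))$ is an equivalence for all admissible $\Phi$.*

*Proof.* For (1), pull the cover back to $W$. Use Lemma 3.1 for finite unions and then take a filtered colimit.

For (2), pull the covering back to $\widetilde W\to W$. Direct image gives an equivalence $D(\widetilde W)_{h\mathbb Z}\simeq D(W)$, as one sees by comparing mapping groups for compact open sets on which the covering map is injective. Apply Lemma 2.3.

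For (3), apply Lemma 3.1 to the finite filtration by the sets $Y'\cup Y^{\le p}$. ∎

## 4. Complexes of seminorms

Let $P$ be a $G$-set with stabilizers in $\mathcal F$, and let $\varphi$ be an equivariant bijection of $P$. A *Garside field* on a locally profinite $G$-space $W$ is an equivariant family of orders $\le_w$ on $P$, for $w\in W$, such that:

* each $(P,\le_w,\varphi)$ is a Garside semilattice of height at most a fixed $n$;
* for all $x,y$, the function $w\mapsto x\vee_wy$ is locally constant.

The condition $x\le_wy$ is then clopen in $w$. The field is *constant* if the order does not depend on $w$. It is *graded* if there are integers $\ell_w(x,y)$, locally constant in $w$ and invariant under the diagonal action of $G$, such that
$$\ell_w(x,y)+\ell_w(y,z)=\ell_w(x,z),\qquad \ell_w(x,y)>0\ \text{ if }x<_wy.$$
Fields pull back along $G$-maps. We fix one and often omit $w$.

### Seminorms

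A *seminorm over $w$* is a function $f\colon P\to\mathbb Z$ with
$$f(x\vee_wy)=\max(f(x),f(y)),\qquad f(\varphi x)=f(x)+1.$$
Seminorms over $w$ are closed under adding integers and under pointwise maxima of pairs. Each $z\in P$ gives a seminorm
$$f_z(y)=\min\{r:y\le_w\varphi^rz\}.$$
The minimum exists, since $y\le\varphi^rz$ for all $r\in\mathbb Z$ would imply $y\le\varphi^{-1}y$. The value $f_z(y)$ is locally constant in $w$. We have $f_z(z)=0$, and a seminorm $f$ satisfies $f\le f_z$ if and only if $f(z)\le0$.

For a finite nonempty $F\subset P$ and $u\in\mathbb Z^F$, put $z_u=\bigvee_{y\in F}\varphi^{-u(y)}y$. Then every seminorm satisfies
$$f|_F\le u\iff f(z_u)\le 0\iff f\le f_{z_u}.\tag{1}$$
So $u$ extends to a seminorm if and only if $f_{z_u}|_F=u$. Both this condition and $z_u$ are locally constant in $w$.

Let $V\subset W\times\mathbb Z^P$ be the closed set of pairs $(w,f)$ with $f$ a seminorm over $w$. For compact open $U\subset W$ and $x\in P$ put
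$$V(U,x)=\{(w,f)\in V:w\in U,\ f(x)=0\}.$$
For each $y$ there is an $r$ with $\varphi^{-r}x\le_wy\le_w\varphi^rx$ throughout $U$, so $|f(y)|\le r$ on $V(U,x)$. Hence $V(U,x)$ is compact open, and $V$ is locally profinite. The group $\mathbb Z$ acts by adding constants. The quotient $V/\mathbb Z$ is homeomorphic to $\{f(x)=0\}$ for any fixed $x$.

Call $(w,f)$ and $(w,f')$ *adjacent* if $f\le f'\le f+1$ or $f'\le f\le f'+1$.

**Lemma 4.1.** *A clique in $V$ has at most $n+1$ elements.*

*Proof.* Let $f_0<\dots<f_p\le f_0+1$ with $p\geq 1$. After applying powers of $\varphi$, we can choose $y_i$ with $f_{i-1}(y_i)=0$ and $f_i(y_i)=1$. Then $f_k(y_i)$ is $0$ for $k<i$ and $1$ for $k\ge i$. Put $x=\varphi^{-1}(y_1\vee\dots\vee y_p)$, so that $f_k(x)\le0$ for all $k$. The chain
$$x<x\vee y_p<x\vee y_p\vee y_{p-1}<\dots<x\vee y_p\vee\dots\vee y_1=\varphi x$$
is strict, because $f_i$ increases when $y_i$ is added. So $p\le n$. ∎

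Give $V/\mathbb Z$ the induced adjacency. Define the complex
$$S=\operatorname{Cl}(V/\mathbb Z),\qquad \pi\colon S\to W,$$
using all compact open sets. The quotient map identifies $\operatorname{Cl}(V(U,x))$ with $\pi^{-1}(U)$.

### The space of lower sets

Let $I$ be the set of pairs $(w,M)$ with $M\subset P$ downward closed for $\le_w$. Give $I$ the basis of open sets
$$O(U;y_1,\dots,y_m)=\{(w,M):w\in U,\ y_1,\dots,y_m\notin M\},$$
with $U$ compact open and $m\ge0$. Let $\rho\colon I\to W$ be the projection. The sets
$$B(U,z)=\{(w,M):w\in U,\ z\in M\}$$
are closed. Let $\mathcal B$ be the thick subcategory of the derived category of $I$ generated by the $\mathbb Z_{B(U,z)}$.

**Lemma 4.2.** *We have $\rho_*\mathbb Z_{B(U,z)}=\mathbb Z_U$, and*
$$\operatorname{RHom}(\mathbb Z_{B(U',y)},\mathbb Z_{B(U,z)})=C(\{w\in U'\cap U:y\le_wz\},\mathbb Z)\tag{2}$$
*lies in degree zero. Composition is multiplication of functions.*

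*Proof.* Define $s\colon U\to I$ by $s(w)=(w,\{y:y\le_wz\})$. Its image lies in $B(U,z)$. The preimages of the basic neighbourhoods of a point $(w,M)\in B(U,z)$ form a basis of compact open neighbourhoods of $w$. Hence $s_*\mathbb Z_U=\mathbb Z_{B(U,z)}$. Composing with $\rho$ gives the first assertion, and adjunction gives the others. ∎

Define a continuous $G$-map over $W$ by
$$\gamma\colon\operatorname{Cl}(V)\to I,\qquad\gamma(w,\sigma)=(w,\{y:f(y)\le0\text{ for all }f\in\sigma\}).$$

Call a compact open set *basic* if it has the form
$$K=\{(w,f)\in V(U,x):f|_F\in\tau\},$$
with the following data.

* The set $F\subset P$ is finite and contains $x$.
* The set $\tau\subset\mathbb Z^F$ is a nonempty chain with largest element $u$. All its elements vanish at $x$ and are at least $u-1$.
* The element $z=z_u$ does not depend on $w\in U$, and $f_z|_F=u$ for all $w\in U$.

For example, $V(U,x)$ is basic, with $F=\{x\}$ and $z=x$.

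**Lemma 4.3.**

1. *If $K$ is basic, the unit $\mathbb Z_{B(U,z)}\to\gamma_*\mathbb Z_{\operatorname{Cl}(K)}$ is an equivalence.*
2. *If $K$ is any clopen subset of $V(U,x)$, then $\gamma_*\mathbb Z_{\operatorname{Cl}(K)}\in\mathcal B$.*

*Proof.* (1) By equation (1), $\gamma$ maps $\operatorname{Cl}(K)$ into $B(U,z)$. We compute the stalk at $(w,M)\in B(U,z)$. Let $K_w$ be the fibre of $K$ over $w$. Fix $y_1,\dots,y_m\notin M$ and put
$$K'=\{f\in K_w:f(y_i)\ge1\text{ for all }i\}.$$
Cliques are totally ordered. So a clique in $K_w$ maps into $O(U;y_1,\dots,y_m)$ exactly when it meets $K'$. Let $T$ be the space of these cliques. By (b), applied to shrinking neighbourhoods of $w$, it suffices to show that $T$ has the cohomology of a point.

For finite $F'\supset F\cup\{y_1,\dots,y_m\}$, restrict the cliques in $T$ to $F'$. This gives finite spaces whose inverse limit is $T$. On each of them, discarding the vertices outside $K'|_{F'}$ is an order-preserving retraction that lies below the identity. It is therefore a homotopy equivalence onto the face poset of the finite simplicial complex $L$ formed by the restrictions of cliques in $K'$. We show that $L$ is contractible.

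Let $h=f_z$. By equation (1), it is the largest element of $K_w$. Since $z\in M$, we have $y_i\not\le z$, so $h\in K'$. For $r\ge0$ put
$$\theta_r(f)=\max(f,h-r).$$
The map $\theta_0$ is constant on $K'$, with value $h$. For $r\ge1$ the map $\theta_r$ does not change $f|_F$, because $f|_F\ge u-1$. So all $\theta_r$ preserve $K'$. They induce simplicial self-maps of $L$, equal to the identity for large $r$.

If $f_0\le\dots\le f_p\le f_0+1$, then for each $i$
$$\theta_{r+1}f_0\le\dots\le\theta_{r+1}f_i\le\theta_rf_i\le\dots\le\theta_rf_p\le\theta_{r+1}f_0+1.$$
Thus the standard triangulation of $L\times[0,1]$ gives a homotopy from $\theta_{r+1}$ to $\theta_r$. So $L$ is contractible, and (b) finishes the proof of (1).

(2) After a finite clopen partition of $U$, membership in $K$ depends only on $f|_F$, for some finite $F\ni x$. Then $\operatorname{Cl}(K)$ is a finite union of sets $\operatorname{Cl}(K_\tau)$. Here $K_\tau=\{(w,f)\in V(U,x):f|_F\in\tau\}$, and $\tau$ is a chain whose extremes differ by at most $1$. Intersections of these sets have the same form.

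Partition $U$ further so that, for every $u$ occurring in some $\tau$, both $z_u$ and $f_{z_u}|_F$ are constant on each part. On each part, delete from $\tau$ the elements that do not extend to seminorms. Each $K_\tau$ is now empty or basic. Apply (c) and part (1). ∎

## 5. The vanishing theorem

**Proposition 5.1.** *Let $W$ carry a constant or graded Garside field. Let $Q\subset W\times P$ be open and invariant, with all fibres $Q_w$ nonempty. Suppose the open set*
$$V^\circ=\{(w,f)\in V:f\text{ is not constant on }Q_w\}$$
*is negligible. Then $D(W)$ is null.*

*Proof.* Let $\Phi$ be admissible. Let $J\subset\operatorname{Cl}(V)$ be the complex defined by the sets $V(U,x)$ with $U\times\{x\}\subset Q$. Let $q\colon J\to S$ be the quotient map. It restricts to a closed embedding on each $\operatorname{Cl}(V(U,x))$, so $q_*$ maps $D(J)$ to $D(S)$. Moreover $\pi q=\rho\gamma$.

*Step 1: $\Phi(\pi_*)$ is split surjective.* Identify $\pi^{-1}(U)$ with $\operatorname{Cl}(V(U,x))$. Lemmas 4.2 and 4.3 show that $\pi_*$ maps $D(S)$ into $D(W)$. They also show that the unit $\mathbb Z_U\to\pi_*\pi^*\mathbb Z_U$ is an equivalence. Hence $\pi_*\pi^*\simeq\mathrm{id}$ on $D(W)$.

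*Step 2: $\Phi(q_*)$ is an equivalence.* Let $S'\subset S$ and $J'\subset J$ be the closed sets of cliques all of whose vertices are constant on $Q_w$. The vertices of $J'$ vanish on $Q_w$. Therefore $q\colon J'\to S'$ is an isomorphism of complexes: over $U$, its inverse normalizes all vertices to vanish at some $x$ with $U\times\{x\}\subset Q$. Restriction to these subcomplexes commutes with $q_*$, as one checks on generators.

By Lemma 3.2(3), it suffices to show that $S^{(p)}\setminus S'$ and $J^{(p)}\setminus J'$ are negligible. The second maps to the first, so we treat the first.

The preimage in $V$ of a clique $\sigma\in S^{(p)}$ is a chain
$$\dots<f_0<\dots<f_p<f_0+1<\dots,$$
order-isomorphic to $\mathbb Z$. The pairs $(\sigma,f)$ with $f$ in this chain form a covering space of $S^{(p)}$. Passing to the successor of $f$ is continuous, since a strict inequality between adjacent seminorms is detected at one element of $P$. This makes the covering a principal $\mathbb Z$-covering with commuting $G$-action.

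Over $S^{(p)}\setminus S'$, the total space is the union over $0\le i\le p$ of the invariant open sets where the $i$-th successor of $f$ lies in $V^\circ$. Each of these maps to $V^\circ$. Now apply Lemma 3.2(1) and (2).

*Step 3: reduction to $\mathcal B$.* By Steps 1 and 2, the map $\Phi(D(J))\to\Phi(D(W))$ is split surjective. By Lemma 4.3 it factors through $\Phi(\mathcal B)$. Thus, for every admissible $\Phi$,
$$\Phi(\mathcal B)=0\ \Longrightarrow\ \Phi(D(W))=0.\tag{3}$$
It remains to show that $\mathcal B$ is null. By Lemma 4.2, $\mathcal B$ is the category of perfect complexes over the linear category described by equation (2).

*Step 4: the graded case.* Multiply a morphism in (2) by the locally constant function $t^{\ell_w(y,z)}$. This defines an equivariant functor $\mathcal B\to\mathcal B[t]$, which is the identity at $t=1$. At $t=0$ it factors through $\bigoplus_{y\in P}D(W)$, a sum of categories induced from stabilizers of $P$. By Lemma 2.2, $\mathcal B$ is null.

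*Step 5: the constant case.* Here $\mathcal B=D(W)\otimes\langle P\rangle$. We first show that $\langle P\times P^{op}\rangle$ is null.

Every interval in $P$ has finite height. Indeed, for $r\ge1$ the monotone map $z\mapsto z'=x\vee\varphi^{-1}z$ sends $[x,\varphi^rx]$ to $[x,\varphi^{r-1}x]$, and $z\in[z',\varphi z']$. By induction, chains in $[x,\varphi^rx]$ have at most $(n+1)^r$ elements.

For $(x,y)\in P\times P^{op}$ put $r=f_y(x)$ and
$$\mu(x,y)=\bigl(r,\,-\operatorname{height}[x,\varphi^ry]\bigr).$$
This function is $G$-invariant. It is strictly increasing for the lexicographic order on $\mathbb Z^2$: raising $x$ or lowering $y$ cannot decrease $r$, and if $r$ is unchanged then the height drops.

So for any finite set of values of $\mu$, the subcategory generated by its preimage has an invariant semiorthogonal decomposition indexed by those values. Each factor is a sum of copies of $\mathbf 1$, indexed by a $G$-set with stabilizers in $\mathcal F$. Taking the filtered union shows that $\langle P\times P^{op}\rangle$ is null.

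It follows that $\mathcal B\otimes\langle P\rangle^{op}$ is null. Apply (3) to the admissible functors $\Phi(-\otimes\langle P\rangle^{op})$. This shows that $D(W)\otimes\langle P\rangle^{op}$ is null. Its opposite category is $\mathcal B$, which is therefore null. ∎

**Theorem 5.2.** *A locally profinite $G$-space $\Omega$ carrying a constant or graded Garside field is negligible.*

*Proof.* An *ideal* is a subset of $P$ that is downward closed and closed under joins. Consider tuples $(\omega,M_1,\dots,M_j)$, where $\omega\in\Omega$ and
$$P=M_0\supset M_1\supset\dots\supset M_j$$
are ideals for $\le_\omega$. They form a closed subset of $\Omega\times(\{0,1\}^P)^j$, with the usual product topology. For such a tuple put
$$Q=\{x\in M_j:\text{for each }1\le i\le j\text{ there is }y_i\in M_{i-1}\setminus M_i\text{ with }y_i\le\varphi x\}.$$
The set $Q$ is upward closed in $M_j$, and $x\in Q$ is an open condition on the tuple. Let $\Omega_j$ be the open set of tuples with $Q\ne\emptyset$. It is a locally profinite $G$-space, and $\Omega_0=\Omega$.

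If $x\in Q$, then
$$x<x\vee y_j<\dots<x\vee y_j\vee\dots\vee y_1\le\varphi x.$$
The inequalities are strict because $x\vee y_j\vee\dots\vee y_{i+1}$ lies in $M_i$ and $y_i$ does not. Thus $\Omega_{n+1}$ is empty, and hence negligible.

Suppose $\Omega_{j+1}$ is negligible, and let $W\to\Omega_j$ be a $G$-map. Pull back the field and $Q$ to $W$. The set $V^\circ$ of Proposition 5.1 is the union, over $c\in\mathbb Z$, of the invariant open sets
$$V_c=\{(w,f):f(x)\le c<f(y)\text{ for some }x,y\in Q_w\}.$$
On $V_c$, extend the tuple by the ideal $M_{j+1}=M_j\cap\{f\le c\}$. This is continuous and equivariant. We check that the longer tuple lies in $\Omega_{j+1}$.

Take $x,y$ as in the definition of $V_c$, and put
$$r=f(y)-c\ge1,\qquad x'=x\vee\varphi^{-r}y,\qquad y_{j+1}=\varphi^{1-r}y.$$
Then $x\le x'\in M_j$, so $x'\in Q_w$. Also $f(x')=c$, so $x'\in M_{j+1}$. Finally $y_{j+1}\le\varphi x'$, $y_{j+1}\in M_j$ and $f(y_{j+1})=c+1$. So $x'$ belongs to the set $Q$ of the longer tuple.

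Thus each $V_c$ is negligible, and so is $V^\circ$ by Lemma 3.2(1). By Proposition 5.1, $D(W)$ is null. Hence $\Omega_j$ is negligible, and descending induction finishes the proof. ∎

## 6. Cube complexes

Let $G$ act on a CAT(0) cube complex $X$ of dimension $d<\infty$, with all point stabilizers in $\mathcal F$.

Pass to the cubical subdivision. Orient each edge from the centre of the smaller original cube to the centre of the larger one. Opposite edges of a square are oriented in parallel. So the two sides of each hyperplane are labelled $0$ and $1$, invariantly under $G$.

Let $\mathcal H$ be the set of hyperplanes. The *Roller compactification* $\Omega\subset\{0,1\}^{\mathcal H}$ consists of all choices $\xi$ of a halfspace $\xi(a)$ for each $a\in\mathcal H$ such that any two chosen halfspaces meet. It is the inverse limit of the vertex sets of the finite convex subcomplexes of $X$, under coordinate projection.

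**Lemma 6.1.** *The space $\Omega$ carries a graded Garside field of height at most $d+1$.*

*Proof.* Fix $\xi\in\Omega$. Order the hyperplanes by setting $a<b$ if $\xi(b)\subsetneq\xi(a)$. For a vertex $x$ let
$$\mathcal H(x)=\{a:x\notin\xi(a)\}.$$
This set is upward closed. Two incomparable elements of it cross, so its antichains have at most $d$ elements.

A minimal element of $\mathcal H(x)$ is adjacent to $x$, since a hyperplane separating it from $x$ would be a smaller element. Crossing minimal elements one at a time gives the following fact: if $A$ is a finite downward closed subset of $\mathcal H(x)$, then $\mathcal H(x)\setminus A=\mathcal H(x')$ for some vertex $x'$.

Let $\delta(x,y)$ be the largest size of a chain in the finite set $\mathcal H(y)\setminus\mathcal H(x)$. It satisfies the triangle inequality, and it vanishes exactly when $\mathcal H(y)\subset\mathcal H(x)$. On $P=X^0\times\mathbb Z$ define
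$$(x,r)\le_\xi(y,s)\iff\delta(x,y)\le s-r,\qquad\varphi(x,r)=(x,r+1).$$
This is a partial order satisfying conditions 1 and 2 in the definition of a Garside semilattice. The group $G$ acts on the first factor of $P$.

*Joins.* Consider $(x,r)$ and $(y,s)$ with $k=s-r\ge0$. Let $A$ be the set of least elements of chains of size $k+1$ in $\mathcal H(y)\setminus\mathcal H(x)$. It is downward closed in $\mathcal H(y)$. Let $y'$ be the vertex with $\mathcal H(y')=\mathcal H(y)\setminus A$. Then $\delta(y,y')=0$ and $\delta(x,y')\le k$, so $(y',s)$ is an upper bound.

Let $(z,s+m)$ be another upper bound. Take a chain of size $e\ge1$ in $\mathcal H(z)\setminus\mathcal H(y')$, with top element $a$.

* If $a\notin\mathcal H(y)$, the whole chain avoids $\mathcal H(y)$. So $e\le\delta(y,z)\le m$.
* Otherwise $a\in A$. The chain then extends above $a$ by $k$ elements, to a chain in $\mathcal H(z)\setminus\mathcal H(x)$. So $e+k\le\delta(x,z)\le m+k$.

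Hence $\delta(y',z)\le m$, and $(y',s)$ is the join. It depends only on the values of $\xi$ on the finitely many hyperplanes separating $x$ and $y$. So it is locally constant in $\xi$.

*Grading.* Put
$$\ell_\xi((x,r),(y,s))=(d+1)(s-r)+|\mathcal H(x)\setminus\mathcal H(y)|-|\mathcal H(y)\setminus\mathcal H(x)|.$$
This is additive, invariant and locally constant. If $(x,r)\le_\xi(y,s)$, then $\mathcal H(y)\setminus\mathcal H(x)$ is a union of at most $s-r$ antichains. Therefore
$$\ell_\xi((x,r),(y,s))\ge(s-r)+|\mathcal H(x)\setminus\mathcal H(y)|,$$
which is positive unless the two elements are equal. Since $\ell_\xi(p,\varphi p)=d+1$, the height is at most $d+1$. ∎

**Proposition 6.2.** *The $G$-category $\mathbf 1$ is null.*

*Proof.* Call $\xi,\eta\in\Omega$ adjacent if they are comparable in $\{0,1\}^{\mathcal H}$ and the hyperplanes on which they differ cross pairwise. This relation is closed and invariant. Its cliques are chains with at most $d+1$ elements. Let $Y=\operatorname{Cl}(\Omega)$.

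By Lemma 6.1 and Theorem 5.2, $\Omega$ is negligible. Taking the least vertex gives a continuous $G$-map $Y^{(p)}\to\Omega$. So $D(Y)$ is null by Lemma 3.2(3). We show that $\mathbf 1$ is a retract of it.

The image of $Y$ in a finite convex subcomplex $L$ is the standard triangulation of $L$ by chains in its cubes. By (a) and (c), $D(Y)$ is generated by the constant sheaves on preimages of closed simplices of such subcomplexes $L$.

For finite convex $L\subset L'$, there is a deformation retraction of $L'$ onto $L$ along the fibres of the coordinate projection. To see this when $L'\neq L$, choose a halfspace of $L'$ that is disjoint from $L$ and minimal with this property. By minimality all its vertices are adjacent to its bounding hyperplane. Collapse the carrier of that hyperplane onto its other side, and repeat.

Consequently the preimage in $L'$ of a closed simplex of $L$ is contractible. By (b), $R\Gamma$ sends every generator above to $\mathbb Z$. Likewise $R\Gamma(Y,\mathbb Z)=\mathbb Z$. So the constant sheaf functor and $R\Gamma$ are equivariant functors $\mathbf 1\to D(Y)\to\mathbf 1$ whose composite is the identity. ∎

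## 7. Proofs of the main results

**Proof of Theorem A.** Let $\mathcal F$ be the family of subgroups that fix a point of $X$. In a cube complex, fixed sets are convex. In the second case, a nonempty fixed set is the order complex of a poset with binary joins. In both cases nonempty fixed sets are contractible. So $X$, barycentrically subdivided if necessary, is a model for $E_{\mathcal F}G$.

The category $\mathbf 1$ is null. For cube complexes this is Proposition 6.2. For Garside semilattices it is Theorem 5.2, applied to the constant field over a point. Now apply Lemma 2.1. ∎

**Proof of Corollary B.** Finite subgroups fix a point of $X$, namely the circumcentre or the join of an orbit. So $\mathcal{FIN}\subset\mathcal F$.

The transitivity principle [BL, Theorem 2.4] says the following. If the isotropy groups of a model for $E_{\mathcal F}G$ satisfy the conjecture for $\mathcal{FIN}$, then the conjectures for $(G,\mathcal F)$ and $(G,\mathcal{FIN})$ are equivalent. It includes the fibered case, and its proof by induction over cells applies unchanged with coefficients.

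Theorem A gives the conjecture for $(G,\mathcal F)$. It also gives the fibered form, since it applies to every group acting on $X$ through a homomorphism to $G$. ∎

**Proof of Corollary C.** Part (2) follows from Corollary B.

For (3), McCammond and Sulway embed each irreducible Euclidean Artin group in a group $\Gamma$ with a Garside structure of infinite type [MS, first three main theorems]. The prefix order makes $\Gamma$ a lattice, and $\varphi(g)=g\Delta$ satisfies conditions 1 and 2, where $\Delta$ is the Garside element. The interval $[1,\Delta]$ is graded by weights bounded away from zero [MS, §2], so the height is finite. The Artin group acts freely by left multiplication, and (2) applies. For reducible groups, take products.

For (1) we use [BKW, Theorem 1.7]. It provides a class of groups satisfying the $K$-theoretic Farrell–Jones conjecture with coefficients in stable $\infty$-categories. The class contains all virtually solvable groups and all subgroups of $GL_N(\mathbb Q)$. It also contains a group $H$ whenever it contains a quotient of $H$ and the preimages of all cyclic subgroups of that quotient. Hence it contains every extension
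$$1\to H'\to H\to H''\to1,\qquad H'\text{ nilpotent},\quad H''\subset GL_N(\mathbb Q).\tag{4}$$

Such a group $H$ satisfies the $KH$-conjecture with coefficients, by the argument of [BL, Theorem 8.4]. Namely, tensor the coefficients with $\mathbb Z[\Delta^\bullet]$ and take the realization. Then pass from virtually cyclic to finite subgroups by transitivity, using that a virtually cyclic group acts on a point or a line with finite stabilizers.

Now let $G\subset GL_m(A)$. The conjecture passes to directed unions [BL, §3], [BEL]; with our coefficients the same proof applies, because $KH$ preserves filtered colimits. So we may assume that $G$ and the ring $A$ are finitely generated. Then $A$ has finitely many minimal primes, and its nilradical $\mathfrak n$ is nilpotent.

For each minimal prime $\mathfrak p$, let $L$ be the fraction field of $A/\mathfrak p$ and let $k$ be its prime field. Choose a normal projective variety $Z$ over $k$ with function field $L$. Since $A$ is finitely generated, the elements of $A/\mathfrak p$ have poles only along finitely many prime divisors $D_1,\dots,D_e$ of $Z$.

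The $\mathcal O_{Z,D_i}$-lattices in $L^m$ form a Garside semilattice of height $m$ with a $G$-action. Let $P$ be the product of these over all $\mathfrak p$ and $i$. If there are no factors, take $P=\mathbb Z$ with trivial action.

Let $H\subset G$ fix a point of $P$. For each $\mathfrak p$, the matrix entries of the image of $H$ in $GL_m(L)$ have poles of uniformly bounded order along the $D_i$, and no other poles. So for some $c$ they lie in
$$H^0\bigl(Z,\mathcal O(cD_1+\dots+cD_e)\bigr),$$
which is finite-dimensional over $k$. The image of $H$ therefore spans a finite-dimensional $k$-algebra. This image is finite if $k$ is finite, and it embeds in some $GL_N(\mathbb Q)$ if $k=\mathbb Q$.

It follows that the image of $H$ in $GL_m(A/\mathfrak n)$ is linear over $\mathbb Q$. The kernel is nilpotent because $\mathfrak n$ is. Thus every isotropy group of the order complex of $P$ has the form (4), and Corollary B applies. ∎

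**Proof of Corollary D.** For a $\mathbb Z/N$-algebra $\Lambda$, the groups $NK_*(\Lambda)$ vanish after inverting $N$ [W1]. Apply this to the polynomial rings over $\Lambda$. The spectral sequence [W2, 1.3] then gives $K(\Lambda)[1/N]\simeq KH(\Lambda)[1/N]$. Taking $\Lambda=RH$ for all subgroups $H\subset G$ identifies the two assembly maps after inverting $N$. Now use Corollary C. ∎
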